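# Dubrovin's conjecture for the Painlevé I hierarchy and the Grava–Kapaev–Klein conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every member of the Painlevé I hierarchy we prove that the tritronquée solution has no poles in an explicit closed sector, all the way to the origin, and that this sector is maximal. We also prove the conjecture of Grava, Kapaev and Klein on the two tritronquée solutions of $P_I^2$. The proofs rest on two vanishing theorems for Riemann–Hilbert problems without reflection symmetry, and need no computer assistance.

## 1. Introduction

### Previous results

Boutroux's tritronquée solution of Painlevé I has no large poles in a sector of opening $8\pi/5$ [Bo]. Dubrovin, Grava and Klein [DGK] conjectured that it has no poles there at all. Joshi and Kitaev [JK] had proved this on the bisecting ray. Costin, Huang and Tanveer [CHT] proved the conjecture by constructing approximate solutions with rigorous error bounds. The same method located the first pole [AT] and treated the Hastings–McLeod solution of Painlevé II [HXZ]. It requires a new numerical construction for each equation.

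For the higher members of the hierarchy, two kinds of results are known.

* There are solutions without *large* poles in sectors: see Dai–Zhang [DZ] and Grava–Kapaev–Klein [GKK].
* The real solutions predicted by Brézin, Marinari and Parisi [BMP] have no *real* poles: see Claeys–Vanlessen [CV] and Claeys [C1].

On numerical evidence, [GKK] conjectured the analogue of Dubrovin's conjecture for the fourth-order equation $P_I^2$. To my knowledge, no such statement has been proved for any member beyond the first.

### Setting

Let $n\ge2$ and $N=n+\frac12$. The member $P_I^{n-1}$ of the hierarchy is an ODE of order $2n-2$; we take its auxiliary time parameters to be zero. Thus $n=2$ is Painlevé I. Solutions are specified by Stokes data. Put
$$\Theta=\lambda^N-x\lambda^{1/2},\qquad M=\frac{\sigma_1+\sigma_3}{\sqrt2},\qquad \sigma_+=\begin{pmatrix}0&1\\0&0\end{pmatrix}=\sigma_-^T .$$
Fix an odd integer $k$ with $1\le k\le n$. We seek a locally bounded $2\times2$ matrix $\Psi(\lambda)$, holomorphic off four rays oriented outward, with $\Psi_+=\Psi_-S$, where
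$$S=I-i\sigma_-\ \text{ on }\mathbb R_+,\qquad S=I-i\sigma_+\ \text{ on }\arg\lambda=\pm k\pi/N,\qquad S=i\sigma_1\ \text{ on }\mathbb R_-,$$
and with
$$\Psi=\big(I+R_1\lambda^{-1}+O(\lambda^{-2})\big)\lambda^{-\sigma_3/4}Me^{\Theta\sigma_3},\qquad\lambda\to\infty. \tag{1}$$
By the standard Lax pair argument, $u=\partial_x(R_1)_{12}$ is, up to rescaling, a meromorphic solution of $P_I^{n-1}$, real for real $x$ [C1, BC, GKK].

Let $V_n$ be the solution with $k=1$. This is the tritronquée solution, and $V_2$ is Boutroux's [K]. For odd $n$, let $U_n$ be the solution with $k=n$. This is the real pole-free solution of [BMP, CV, C1].

### New results

Define
$$p_n(z)=\sum_{j=0}^{n-1}\binom{2j}{j}4^{-j}z^{n-1-j}.$$
Let $z_1$ be its zero of least positive argument, and set
$$A_n=\frac{n}{2n+1}\big(\pi+\arg(z_1-1)\big),\qquad \varepsilon_n=\min_{p_n(z)=0}|\arg(1-z)|.$$
Closed sectors include the origin.

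**Theorem 1.** *For every $n\ge2$, $V_n$ has no poles in the sector $|\arg x|\le A_n$. The sector is maximal: $V_n$ has sequences of poles tending to infinity with arguments tending to $A_n$ and to $-A_n$.*

Since $A_2=4\pi/5$, the case $n=2$ is Dubrovin's conjecture, for which we obtain a short new proof. All other cases are new.

**Theorem 2.** *For every odd $n\ge3$, $U_n$ has no poles in the sectors*
$$|\arg x|\le\frac{n\varepsilon_n}{2n+1},\qquad |\arg(-x)|\le\frac n{2n+1}\min\Big(\pi+\varepsilon_n,\frac{3\pi}{n-1}\Big).$$

For $n=3$ we have $z_1=(-1+i\sqrt5)/4$ and $\varepsilon_3=\arctan(1/\sqrt5)$. The functions $V_3$ and $U_3$ are the solutions $V_0$ and $U_0$ of [GKK] at $t=0$, whose independent variable is $\mathsf x=-105^{-1/7}x$. This gives the following.

**Corollary 3 (the Grava–Kapaev–Klein conjecture).** *Consider $u''''+10u'^2+20uu''+40(u^3+6\mathsf x)=0$, and let $\varepsilon=\arctan(1/\sqrt5)$.*

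* *$V_0$ has no poles in $|\arg(-\mathsf x)|\le\frac{6\pi}7-\frac37\varepsilon$.*
* *$U_0$ has no poles in $|\arg \mathsf x|\le\frac{3\pi}7+\frac37\varepsilon$ or in $|\arg(-\mathsf x)|\le\frac37\varepsilon$.*

Here the parameter $t$ of $P_I^2$ is zero, as in the figures that accompany the conjecture. Nothing is claimed about these sectors for $t\neq0$. I also do not claim that the second sector in Theorem 2 is maximal for $n\ge5$.

### Method

Claeys [C2] observed that Dubrovin's conjecture would follow from a vanishing lemma. The usual vanishing lemmas require reflection symmetry, and hence real $x$. We prove two that do not. The first is an exact $L^2$ inequality, related in spirit to Bertola's norm estimate for Painlevé II [Be]. The second is a conformally invariant degree estimate, in the spirit of Bär's eigenvalue bound for the Dirac operator on the sphere [Bä].

## 2. Poles and null triples

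Put $k_0=0$, $k_{\pm1}=\pm k$, $k_{j+3}=k_j+2n+1$ and $\omega_j=k_j\pi/N$. Then $k_j\equiv j\pmod 2$. Fractional powers are continued in $\arg\lambda$.

A *null triple* consists of entire functions $\psi_j=\psi_{j+3}$, not all zero, such that
$$\psi_{-1}+\psi_0+\psi_1=0,\qquad \psi_je^{(-1)^j\Theta}=O(|\lambda|^{-3/4})\quad\text{for }\omega_{j-1}\le\arg\lambda\le\omega_{j+1}. \tag{2}$$

**Lemma 4.** *If $x$ is a pole of $u$, there is a null triple at $x$.*

*Proof.* We use the standard Fredholm alternative ([Z], [DKMVZ, §5.3]; see also [C1, §2.1]). Replace $\Psi$ by $\Psi e^{-\Theta\sigma_3}M^{-1}\lambda^{\sigma_3/4}$ in $|\lambda|>1$, and by its analytic continuation from one sector in $|\lambda|<1$. The resulting problem is normalized at infinity. It is Fredholm of index zero and depends holomorphically on $x$. So $u$ is holomorphic at $x$ unless some nonzero row vector $\mathbf c$ has the jumps of $\Psi$ and satisfies $\mathbf c\,e^{-\Theta\sigma_3}=O(|\lambda|^{-3/4})$.

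The jumps force $\mathbf c$ to have the following form in the four sectors, listed counterclockwise from $\arg\lambda=-\pi$:
$$(-i\psi_{-1},-\psi_1),\quad(-i\psi_{-1},\psi_0),\quad(i\psi_1,\psi_0),\quad(i\psi_1,-\psi_{-1}).$$
Here the $\psi_j$ are entire and sum to zero. The bound on $\mathbf c$ gives (2). ∎

We record three consequences of (2).

**(a)** The relation $\psi_j=-\psi_{j\pm1}-\psi_{j\pm2}$ extends the bound on $\psi_j$ to closed subsectors of $\omega_{j-1}-\frac\pi{2N}<\arg\lambda<\omega_{j+1}+\frac\pi{2N}$.

**(b)** No $\psi_j$ vanishes identically. Otherwise $\psi_{j+1}=-\psi_{j+2}$ would be $O(e^{-|\operatorname{Re}\Theta|})$ for $\omega_{j+1}\le\arg\lambda\le\omega_{j+1}+\pi/N$. In the variable $\lambda^N$, this is a bounded holomorphic function in a half-plane that decays exponentially on the boundary. Such a function is zero.

**(c)** Given $a\in\mathbb C$, put $\zeta=(\lambda-a)^{1/2}$. Let $g$ be the odd polynomial in $\zeta$ with $g=\Theta+O(\lambda^{-1/2})$. Then $\Theta$ may be replaced by $g$ in (2).

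## 3. A vanishing theorem for three rays

**Proposition 5.** *Suppose there are $a\in\mathbb C$ and angles $\alpha_j=\alpha_{j-3}+2\pi$ such that*
$$|\alpha_j-\omega_j|\le\frac\pi{2N},\qquad(-1)^j\operatorname{Re}g\ge0\ \text{ on }\arg(\lambda-a)=\alpha_j .$$
*Then there is no null triple.*

*Proof.* Suppose there is one. Put $f_j=\psi_je^{(-1)^jg}$ and $w_j=e^{-2(-1)^jg}$, so that
$$f_{j-1}+f_{j+1}=-w_jf_j .$$
By Phragmén–Lindelöf, $w_j$ is bounded between the rays from $a$ with directions $\omega_j$ and $\alpha_j$. Together with (a), the relation then gives $f_j=O(|\lambda|^{-3/4})$ for $\alpha_{j-1}\le\arg(\lambda-a)\le\alpha_{j+1}$.

The entire function $\Phi_j(t)=(-1)^je^{t/2}f_j(a+e^t)$ therefore decays exponentially at both ends of the strip $\alpha_{j-1}\le\operatorname{Im}t\le\alpha_{j+1}$. Also $\Phi_{j+3}(t+2\pi i)=\Phi_j(t)$, and
$$|\Phi_{j-1}+\Phi_{j+1}|\le|\Phi_j|\quad\text{on }\operatorname{Im}t=\alpha_j. \tag{3}$$
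Set
$$c_j(\xi)=\int_{\mathbb R}\Phi_j(t+i\alpha_j)e^{-i\xi t}dt,\qquad q_j=e^{\xi(\alpha_{j+1}-\alpha_j)}.$$
Both are 3-periodic in $j$. Shifting contours shows that on the line $\operatorname{Im}t=\alpha_j$, the Fourier transforms of $\Phi_{j+1}$ and $\Phi_{j-1}$ are $q_jc_{j+1}$ and $c_{j-1}/q_{j-1}$.

The key is the following identity, with sums over $j\bmod3$:
$$\sum_j\Big|q_jc_{j+1}+\frac{c_{j-1}}{q_{j-1}}\Big|^2-\sum_j|c_j|^2=\Big|\sum_j\frac{q_{j-1}}{q_j}c_j\Big|^2+\sum_j(q_{j-1}^2-1)(1-q_j^{-2})|c_j|^2. \tag{4}$$
Indeed, on both sides $|c_j|^2$ has coefficient $q_{j-1}^2+q_j^{-2}-1$, and $c_{j+1}\bar c_{j-1}$ has coefficient $q_j/q_{j-1}$.

By (3) and Plancherel, the integral of the left side of (4) is at most zero. The sequence $\alpha_j$ is nondecreasing, so every term on the right is nonnegative. Since $\omega_{j+1}-\omega_{j-1}\ge2\pi/N$, at most one of the three gaps $\alpha_{j+1}-\alpha_j$ vanishes. So for some $j$ we have $(q_{j-1}^2-1)(1-q_j^{-2})>0$ for all $\xi\ne0$. Then $c_j=0$, which contradicts (b). ∎

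## 4. A conformally invariant vanishing theorem

For $V_n$ with $n\ge3$ we need curved contours. For $L\in\mathbb R$ let
$$\Omega_L=\{s=X+iY:\ X>-\min(|Y|,|Y-L|)\}.$$
This is the plane with two closed right-angled cones removed. The cones open to the left and have tips $0$ and $iL$.

**Proposition 6.** *Let $k=1$. Suppose that for some $a$ and $L$ there is a holomorphic function $\zeta(s)$ on $\Omega_L$ such that*
$$2g(\zeta(s))=s,\qquad\zeta(s)\sim(s/2)^{1/(2N)}\ \ (s\to\infty),\qquad\zeta(s)\to0\ \ (s\to0).$$
*Then there is no null triple.*

*Proof.* The map $\lambda(s)=a+\zeta(s)^2$ is injective. Otherwise $\zeta(-s)=-\zeta(s)$ at some point. Two inverse branches that agree at a point agree nearby, so this identity would hold on a component of $\Omega_L\cap(-\Omega_L)$. The two components lie in $Y>0$ and $Y<0$, and both are unbounded. This contradicts the behaviour at infinity.

We use $s$ as a coordinate on $\lambda(\Omega_L)$. Let $\gamma$ be the arc $\lambda([0,\infty))$, which runs from $a$ to infinity.

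**Step 1: a cutoff.** Put
$$\kappa_0(s)=\exp\big(-\max(-X,\ |Y|,\ \operatorname{arccosh}e^X)\big),$$
omitting the last entry when $X<0$. Define
$$\kappa(s)=\max\big(\kappa_0(s),\kappa_0(s-iL)\big),\qquad\chi=\kappa e^{-X},\qquad K=\chi e^s=\kappa e^{iY}.$$
Then $\chi=1$ outside $\Omega_L$, and
$$1-\chi(X)=\sqrt{1-e^{-2X}}\qquad(X\ge0). \tag{5}$$
The function $K$ and its gradient decay exponentially. It is continuous, and it is locally Lipschitz away from $0$ and $iL$. Its variation on small circles about those two points tends to zero, so they may be excised harmlessly in Stokes' formula below.

The level set $\kappa_0=e^{-t}$ bounds the rectangle $[-t,b]\times[-t,t]$, where $b=\log\cosh t$. Integrating over the left sides, the horizontal sides and the right sides gives
$$\int_{\mathbb C}\big(|\nabla\kappa_0|^2+\kappa_0^2\big)=\int_0^\infty e^{-2t}\big[4t+4(t+b)+2t(\tanh t+\coth t)\big]dt=1+2\log2+\Big(\frac{\pi^2}4-1\Big).$$
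Now $4|\bar\partial K|^2=(\kappa_X-\kappa)^2+\kappa_Y^2$, and $\kappa\kappa_X$ integrates to zero. Since $\kappa$ is the maximum of two translates of $\kappa_0$,
$$\mathcal E:=\int_{\mathbb C}|\bar\partial K|^2\le\log2+\frac{\pi^2}8<2<\frac{2\pi}3. \tag{6}$$

**Step 2: a vector with a unitary jump.** Suppose there is a null triple. Choose the branch of $g$ on $\mathbb C\setminus\gamma$ that equals $s/2$ where $Y>0$. It equals $-s/2$ where $Y<0$. Let $\chi_\pm=1-\chi$ on $\lambda(\Omega_L\cap\{\pm Y>0\})$, and let $\chi_\pm=0$ elsewhere. Define $v=(v_1,v_2)$ by
$$v_1=(\psi_1+\chi_-\psi_{-1})e^{-g},\qquad v_2=(\psi_{-1}+\chi_+\psi_1)e^{g}.$$
This vector is continuous off $\gamma$, and $\bar\partial v=0$ almost everywhere outside $\lambda(\Omega_L)$. Inside $\lambda(\Omega_L)$,
$$\begin{aligned}v_1&=\psi_1e^{-s/2},&v_2&=-\psi_0e^{s/2}-Kv_1&&(Y>0),\\ v_2&=\psi_{-1}e^{-s/2},&v_1&=-\psi_0e^{s/2}-Kv_2&&(Y<0).\end{aligned} \tag{7}$$
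The domain $\lambda(\Omega_L)$ is asymptotic to the sector $|\arg\lambda|<3\pi/(4N)$. Hence (2), (a) and (7) give
$$v=O(|\lambda|^{-3/4})\quad\text{uniformly in all directions.} \tag{8}$$

On $\gamma$, define $\beta$ by $\cos\beta=e^{-X}$. It increases from $0$ to $\pi/2$. By (5), the boundary values from $Y>0$ and $Y<0$ are
$$v^+=e^{X/2}\big(\psi_1\cos\beta,\ \psi_{-1}+\psi_1\sin\beta\big),\qquad v^-=e^{X/2}\big(\psi_1+\psi_{-1}\sin\beta,\ \psi_{-1}\cos\beta\big).$$
These differ by a rotation. With $f_\pm=v_1\pm iv_2$,
$$f_\pm(v^-)=e^{\mp i\beta}f_\pm(v^+). \tag{9}$$

**Step 3: a potential.** On $\mathbb C^2\setminus\{0\}$ define the $C^2$ function
$$P(v)=\log\big(|f_+|+|f_-|\big)-\frac{|f_+f_-|}{(|f_+|+|f_-|)^2}.$$
It satisfies $P(cv)=\log|c|+P(v)$ for scalars $c\ne0$, and $P(v)=\log|v|+O(1)$. Put $t=|f_+/f_-|$ and $m=t^2(t+3)/(1+t)^3\in[0,1]$. Then
$$dP=m\,d\log|f_+|+(1-m)\,d\log|f_-|.$$
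The conjugate form is $\varpi=m\,d\arg f_++(1-m)\,d\arg f_-$. Let $R=v_2/v_1$. Since $dm/dt=6t/(1+t)^4$ and $f_+/f_-=(1+iR)/(1-iR)$,
$$d\varpi=\frac{24\,dA(R)}{(|R+i|+|R-i|)^4},\qquad\text{so}\qquad 0\le d\varpi\le\tfrac32\,dA(R), \tag{10}$$
where $dA$ is Euclidean area. The same formula holds with $1/R$ in place of $R$.

**Step 4: counting.** Let $\mathcal M(r)$ be the mean of $P(v)$ over $|\lambda|=r$. We claim that for large $r$,
$$\mathcal M(r)\ge-\Big(\frac14+\frac{3\mathcal E}{4\pi}\Big)\log r-O(1). \tag{11}$$
By (6), the coefficient in parentheses is less than $3/4$. So (11) contradicts (8) and finishes the proof.

The zeros of $v$ are the common zeros of the $\psi_j$. Divide the $\psi_j$ by an entire function $h$ having exactly these zeros, with multiplicity. Circular means of $\log|h|$ are nondecreasing, so it suffices to prove (11) when $v$ has no zeros. We will use only (7) and (9).

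By (7), $\bar\partial R=-\bar\partial K$ where $Y>0$, and $\bar\partial(1/R)=-\bar\partial K$ where $Y<0$. The Jacobian of $R$ is $|\partial R|^2-|\bar\partial R|^2$, and $\mathcal E$ is conformally invariant. So (10) gives
$$\int_{|\lambda|<r}v^*d\varpi\ge-\tfrac32\mathcal E .$$
By (9), the jump of $v^*\varpi$ across $\gamma$ is $\pm(1-2m)\,d\beta$. Its integral has modulus at most $\pi/2$. Stokes' formula on the slit disc gives
$$\oint_{|\lambda|=r}v^*\varpi\ge-\frac\pi2-\frac32\mathcal E .$$
Finally, $P(v)$ is continuous across $\gamma$ by (9). For $\lambda=re^{i\vartheta}$,
$$r\,\partial_rP(v)-\varpi(\partial_\vartheta v)=dP(2\bar\lambda\,\partial_{\bar\lambda}v)=O\big(r|\partial_{\bar\lambda}K|\big),$$
which is exponentially small. Thus $r\mathcal M'(r)\ge-\frac14-\frac{3\mathcal E}{4\pi}-O(1/r)$. Integrating proves (11). ∎

## 5. The $g$-function and the proof of Theorem 2

We use the $g$-function of [C1, GKK] in integral form. With $\mu=z-1$, put
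$$F(z)=N\int_1^z(z-t)^{1/2}t^{n-1}dt=\mu^{1/2}H(z),\qquad H(z)=N\mu\int_0^1(1-t)^{1/2}(1+t\mu)^{n-1}dt .$$
Thus $H=\sum_{l=1}^nh_l\mu^l$ with every $h_l>0$. Splitting the first integral at $0$ gives
$$F=cz^N-N\int_0^1(z-t)^{1/2}t^{n-1}dt=cz^N-\frac Nnz^{1/2}+O(z^{-1/2}),\qquad c=N\,B(\tfrac32,n). \tag{12}$$
Consequently
$$g=\frac{a^N}cF(\lambda/a)\qquad\text{when}\qquad x=\frac N{nc}a^n. \tag{13}$$
We always choose $a$ in this way. At $x=0$, Proposition 5 applies with $a=0$ and $\alpha_j=\omega_j$, so we assume $x\ne0$.

We have
$$F'=cN\mu^{1/2}p_n(z),\qquad zF'=N(F+\mu^{1/2}). \tag{14}$$
The first identity holds because $p_n$ is the polynomial part of $z^{n-1/2}(z-1)^{-1/2}$. The second follows by differentiating $F=Nz^N\int_{1/z}^1(1-t)^{1/2}t^{n-1}dt$.

**Theorem 1 for $n=2$.** Here $g=\zeta^5+\frac52a\zeta^3$. If $|\arg x|\le4\pi/5$, take $|\arg a|\le2\pi/5$, $\alpha_0=0$ and $\alpha_{\pm1}=\pm3\pi/5$. On the first ray $\operatorname{Re}g\ge0$. On the other two rays $\operatorname{Re}\zeta^5=0$ and $\cos(\arg a\pm9\pi/10)\le0$. Proposition 5 and Lemma 4 now prove Dubrovin's conjecture. Maximality is known in this case [Bo, CCH].

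**Lemma 7.** *Let $n\ge3$ be odd. Then $\varepsilon_n<\pi/n$, and $\operatorname{Im}H\ge0$ for $\pi-\varepsilon_n\le\arg\mu\le\pi$. Also $H(z)<0$ for real $z<1$.*

*Proof.* Integration by parts gives
$$H'=\frac N2\int_0^1t(1-t)^{-1/2}(1+t\mu)^{n-1}dt ,$$
which is positive for real $\mu$. This proves the last claim. It also shows that $p_n$, a multiple of $H'+H/(2\mu)$, has no real zeros.

Consider the polynomial
$$Q_\eta(r)=\frac{\operatorname{Im}H(1+re^{i(\pi-\eta)})}{r\sin\eta}=\sum_{l=1}^n(-r)^{l-1}h_l\frac{\sin l\eta}{\sin\eta}.$$
We have $Q_0(r)=H'(1-r)>0$. For $0\le\eta<\pi/n$, the constant and leading coefficients are positive. At $\eta=\pi/n$, the polynomial is negative for large $r$. So there is a least $\eta_*\in(0,\pi/n)$ for which $Q_{\eta_*}$ has a positive zero, and that zero is multiple.

At the corresponding point $z$, both $H$ and $\mu H'$ are real. By (14),
$$\frac z\mu\Big(\mu H'+\frac H2\Big)=N(H+1).$$
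Since $z/\mu$ is not real, both sides vanish, and $p_n(z)=0$. Conversely, $H=-1$ at every zero of $p_n$, so no zero has $0<\eta<\eta_*$. Hence $\eta_*=\varepsilon_n$. ∎

*Proof of Theorem 2.* Call a real number $\beta$ *admissible* if there is an $\omega$ with $|N\omega-\beta|\le\pi/2$ and $\operatorname{Re}(e^{-i\beta}F)\ge0$ on the ray $\arg\mu=\omega$. By (13), Proposition 5 applies if
$$\beta_j=k_j\pi-N\arg a$$
is admissible for three consecutive values of $j$.

*Every $\beta$ with $|\beta|\le\frac\pi2+\frac{3\pi}{2n-2}$ is admissible.* For $|\beta|\le\pi/2$, take $\omega=0$. For $\beta=\pi/2+\tau$ with $\tau>0$, take $\omega=2\tau/3$. The terms $e^{-i\beta}h_l\mu^{l+1/2}$ then have arguments between $-\pi/2$ and $N\omega-\beta=(n-1)\omega-\pi/2\le\pi/2$. Negative $\beta$ follow by reflection.

*Every $\beta$ with $|\beta-N\pi|\le(\pi+\varepsilon_n)/2$ is admissible.* For $|\beta-N\pi|\le\pi/2$, take $\omega=\pi$, where $F=e^{iN\pi}|F|$. For $\beta=n\pi-\eta/2$ with $0\le\eta\le\varepsilon_n$, take $\omega=\pi-\eta$. By Lemma 7,
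$$\operatorname{Re}(e^{-i\beta}F)=|\mu|^{1/2}\operatorname{Im}H\ge0,\qquad|N\omega-\beta|=|\pi/2-n\eta|\le\pi/2 .$$
The remaining values follow from the reflection $(\omega,\beta)\mapsto(2\pi-\omega,2N\pi-\beta)$.

If $|N\arg a|\le\varepsilon_n/2$, then $\beta_0,\beta_1,\beta_2$ lie within $\varepsilon_n/2$ of $0,n\pi,(n+1)\pi$. They are admissible, and this gives the first sector.

If $N\arg a=-N\pi-\tau$, then
$$(\beta_{-2},\beta_{-1},\beta_0)=\Big(\tau-\frac\pi2,\ \tau+\frac\pi2,\ N\pi+\tau\Big).$$
These are admissible when $2|\tau|\le\min(\pi+\varepsilon_n,3\pi/(n-1))$. This gives the second sector. ∎

## 6. The pole-free sector of $V_n$

Let $n\ge3$, and write
$$z_1=re^{i\vartheta},\qquad\delta=\tfrac12\arg(z_1-1),\qquad w_1=F(z_1).$$
By (14), $w_1=-(z_1-1)^{1/2}$, which has argument $\pi+\delta$.

**Lemma 8.** *The zero $z_1$ is uniquely defined, and:*

1. *$\frac{3\pi}{2n-1}\le\vartheta\le\frac{2\pi}n$;*
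2. *$2\delta-\vartheta\le\frac{3\pi}4$;*
3. *no zero of $p_n$ is closer to $1$ than $z_1$.*

*Proof.* The ratios of consecutive coefficients of $p_n$ are $(2j-1)/(2j)$. By the Eneström–Kakeya theorem, all zeros satisfy $\frac12\le|z|<1$.

Put $m=n-\frac12$. By (12), a zero with $0<\arg z\le\pi$ satisfies
$$B(\tfrac12,n)\,z^m=J(z),\qquad J(z)=\int_0^1(z-t)^{-1/2}t^{n-1}dt. \tag{15}$$
Since $-\pi/2\le\arg J\le-\frac12\arg z$, there is an integer $l\ge1$ with
$$\frac{2\pi l-\pi/2}m\le\arg z\le\frac{2\pi l}n .$$
Exactly one zero has $l=1$. For $n=3$ this is explicit. For $n\ge4$, apply the argument principle to $B(\frac12,n)z^m-J$ in the sector $\pi/m<\arg z<3\pi/m$. On the sides, this function is nonzero and has nonpositive real part. On a large arc, its argument increases by $2\pi+o(1)$. So the sector contains exactly one zero. This proves assertion 1, and shows that the other zeros in the closed upper half-plane have $\arg z\ge7\pi/(2m)$.

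Next we show that
$$1-r<\sin(\vartheta/2). \tag{16}$$
The integrand of $J$ lies in one quadrant, and $|z_1-t|\le|z_1-1|+1-t$. Jensen's inequality for the probability measure $nt^{n-1}dt$ therefore gives
$$|J(z_1)|^2\ge\frac1{2n^2\big(|z_1-1|+1/(n+1)\big)}.$$
Log-convexity of $\Gamma$ gives $B(\frac12,n)^2\le\pi/m$. Also
$$|z_1-1|^2=(1-r)^2+4r\sin^2(\vartheta/2). \tag{17}$$
Suppose (16) fails. Then $|z_1-1|\le\sqrt5(1-r)$, and
$$y:=m(1-r)\ge m\sin\frac{3\pi}{4m}\ge\frac52\sin\frac{3\pi}{10}>2 .$$
Equation (15) now yields
$$e^{2y}\le r^{-2m}\le2\pi(n/m)^2(\sqrt5y+1)<9.1(\sqrt5y+1).$$
This is false for $y\ge2$: at $y=2$ the left side exceeds $54$ and the right side is below $50$, and the left side grows faster. So (16) holds.

Since $2\delta-\vartheta=\arg(r-e^{-i\vartheta})$, assertion 2 says that $\cos\vartheta-r\le\sin\vartheta$. This is trivial for $\vartheta\ge\pi/2$, and follows from (16) otherwise.

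Assertion 3 is clear for $n=3$. For $n\ge4$, any other zero in the closed upper half-plane satisfies
$$|z-1|\ge(1+|z|)\sin\frac{\arg z}2\ge\frac32\sin\frac{7\pi}{4m}.$$
For $n=4$ the right side is $3/2$, whereas $|z_1-1|<\sqrt2$ because $\vartheta\le\pi/2$. For $n\ge5$, (16) and (17) give $|z_1-1|\le\sqrt5\sin(\pi/n)$. The ratio $\sin(7t/4)/\sin t$ decreases on $(0,\pi/5]$, and exceeds $3/2$ at $t=\pi/5$. Hence $|z-1|>\frac94\sin(\pi/n)>|z_1-1|$. ∎

Put $\nu=\vartheta-\delta$, and define
$$W_0=\{w:\ 0<\arg w<\pi+\delta\},\qquad W_1=\{w:\ \pi/2<\arg(w-w_1)<2\pi+\nu\}.$$

**Lemma 9.** *On each $W_i$, $F$ has a holomorphic inverse with values in $\Sigma=\{0<\arg z<\vartheta\}$. Both inverses are asymptotic to $(w/c)^{1/N}$, and they agree on $W_0\cap\{\operatorname{Re}w<\operatorname{Re}w_1\}$. The inverse on $W_1$ tends to $z_1$ as $w\to w_1$.*

*Proof.* Parametrize the upper side of $\Sigma$ by $z=z_1e^t$, $t\in\mathbb R$. Differentiating (14) gives
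$$F_{tt}=NF_t+Nh,\qquad h=\frac z{2(z-1)^{1/2}},\qquad F_t(0)=0 .$$
Hence
$$F_t=N\int_0^te^{N(t-\tau)}h(\tau)\,d\tau .$$
As $t$ increases, $\arg h$ increases from $\vartheta-\pi/2$ to $\vartheta/2$, and it equals $\nu$ at $t=0$. This gives two facts.

* On the *outer ray* $t>0$, both $F_t$ and $F-w_1$ have arguments in $(\nu,\vartheta/2)$.
* On the *inner segment* $t<0$, both $-F_t$ and $F-w_1$ have arguments in $(\vartheta-\pi/2,\nu)$.

By (14), $F(0)=-i$. Also $\nu<\delta$. So the image of the inner segment lies in the strip $\operatorname{Re}w_1<\operatorname{Re}w<0$, below the line through $0$ and $w_1$. In particular, it misses $W_0$. The image of the outer ray misses $W_1$.

Now lift vertical lines by $F$. The only zeros of $F'$ in $\overline\Sigma$ are $1$ and $z_1$. Along an upward lift, the derivative of $\arg z$ has the sign of $\operatorname{Re}(zF')$. So upward lifts cross the inner segment and $(1,\infty)$ into $\Sigma$, and cross the outer ray out of $\Sigma$. The segment $[0,1]$ is itself part of a lifted vertical line, namely the real half-line $z\le1$. Therefore:

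* an upward lift can leave $\Sigma$ only through the outer ray or $z_1$;
* a downward lift can leave $\Sigma$ only through the inner segment, $z_1$ or $[1,\infty)$.

For $w\in W_0$, the vertical ray above $w$ lies in $W_0$. Lift it downward from infinity, starting with $N\arg z=\pi/2$. The lift cannot leave $\Sigma$. This defines the inverse on $W_0$.

For $w\in W_1$, the vertical ray below $w$ lies in $W_1$. Lift it upward from infinity, starting with $N\arg z=3\pi/2<N\vartheta$. This lift cannot leave $\Sigma$ either, and it defines the inverse on $W_1$.

For very negative $\operatorname{Re}w$, both constructions give the inverse of $F$ at infinity with $\pi/2<N\arg z<3\pi/2$. So they agree on the convex set $W_0\cap\{\operatorname{Re}w<\operatorname{Re}w_1\}$.

Finally, $F_{tt}(0)=Nh(0)\neq0$, and $|\nu|<\pi/2$. So one downward lift enters $\Sigma$ at $z_1$. Along it $\operatorname{Re}F=\operatorname{Re}w_1$, so it cannot leave $\Sigma$. It tends to infinity with $N\arg z\equiv3\pi/2\pmod{2\pi}$. Since $N\vartheta<7\pi/2$, the limit is $3\pi/2$. This lift is thus the one used on $W_1$, which proves the last assertion. ∎

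*Proof that $V_n$ has no poles in $|\arg x|\le A_n$.* By conjugation, assume $\arg x\le0$. In (13), choose $a$ with
$$N\arg a=-\varphi,\qquad0\le\varphi\le\pi/2+\delta .$$
Then $s=2g=\rho F$, where $\rho=2a^N/c$. Put $p=\rho w_1$, so that $\arg p=\pi+\delta-\varphi\ge\pi/2$.

The function $F$ maps $(1,\infty)$ diffeomorphically onto $(0,\infty)$. By reflection, the inverse on $W_0$ extends to $|\arg w|<\pi+\delta$, with sheets distinguished by the argument. This gives a branch $\zeta(s)$ for $-3\pi/4<\arg s<\arg p$. It has the limits at $0$ and $\infty$ required by Proposition 6.

If $\arg p\ge3\pi/4$, Proposition 6 applies with $L=0$.

Otherwise take $L=\operatorname{Im}p$. We must continue the branch to $\Omega_L\cap\{\arg s\ge\arg p\}$. This set has two parts.

* In the part with $Y<L$, we have $|s|\le|X|+Y<L\le|p|$. By (14), the nonzero critical values of $F$, viewed as a polynomial in $\mu^{1/2}$, are $\pm(z-1)^{1/2}$ with $p_n(z)=0$. By Lemma 8(3), $2g$ has no critical values in $0<|s|<|p|$. So the branch continues to this part.

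* In the part with $Y>L$, we have $\arg p\le\arg(s-p)<3\pi/4$. By Lemma 8(2), $w=s/\rho$ satisfies
$$\pi+\delta\le\arg(w-w_1)<\frac{5\pi}4+\delta\le2\pi+\nu .$$
So $w\in W_1$, and Lemma 9 gives the continuation.

Proposition 6 and Lemma 4 complete the proof. ∎

## 7. Maximality of the sector

Let $n\ge3$. We apply the Deift–Zhou method, as in [DKMVZ, C1], in the variable $z=\lambda/a$. Here $\rho=2a^N/c\to\infty$ and $\arg\rho\to-\varphi_*$, where $\varphi_*=\pi/2+\delta$.

**Contours.** Take the inverse branch of §6 for $\rho=e^{-i\varphi_*}$, so that $p=iL$. Lift the following three paths to the $z$-plane:

* the positive axis;
* the ray $\arg s=-2\pi/3$;
* a path from $0$ to $p$ in $\Omega_L\cap\{X<0\}$, followed by the ray $p+e^{2\pi i/3}\mathbb R_+$.

The lifts $\gamma_0,\gamma_{-1},\gamma_1$ start at $1$, are otherwise disjoint, and end in the correct Stokes sectors. By Lemma 9, $\gamma_1$ passes through the simple saddle $z_1$, from one valley to the other.

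Deform the three Stokes rays to these fixed contours, move the cut to an arc from $1$ between $\gamma_1$ and $\gamma_{-1}$, and multiply $\Psi$ on the right by $e^{-g\sigma_3}$. After a constant left factor, we obtain a matrix
$$\big(I+T_1/z+O(z^{-2})\big)E(z),\qquad E=(z-1)^{-\sigma_3/4}M .$$
Comparison with (1) gives
$$(R_1)_{12}=a^{1/2}(T_1)_{12}+\text{const}\cdot a^{n+1}. \tag{18}$$
The matrix $E$ accounts for the jump on the cut. The other jumps are $I-ie^{-\rho F}\sigma_-$ on $\gamma_0$ and $I-ie^{\rho F}\sigma_+$ on $\gamma_{\pm1}$. They are exponentially close to $I$ outside small discs about $1$ and $z_1$.

**Parametrices.** At $1$, the standard Airy parametrix matches $E$ up to $I+O(1/\rho)$. At $z_1$, use $E(I+C\sigma_+)$, where $C$ is the Cauchy transform of $-ie^{\rho F}$ along an arc of $\gamma_1$ extending slightly beyond the disc.

Suppose that $\xi=\rho^{-1/2}e^{\rho w_1}$ stays bounded. By Laplace's method, on the boundary of the disc,
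$$C(z)=\frac{b\,\xi}{z-z_1}+o(1),$$
where $b\ne0$ is a constant. So the jumps of the error problem converge in $L^1\cap L^\infty$ to those of a problem on this one circle. Its jump is
$$I+\frac{\xi D(z)}{z-z_1},\qquad D=bE\sigma_+E^{-1}.$$

**The limit problem.** Write $D=D_0+D_1(z-z_1)+\cdots$. Since $E^{-1}E'=-\sigma_1/(4(z-1))$,
$$D_0^2=0,\qquad D_0D_1=d\,D_0,\qquad d=-\frac b{4(z_1-1)}\neq0,\qquad(D_0)_{12}\ne0 .$$
For $\xi\ne1/d$, the limit problem is solved outside the circle by
$$I+\frac{\xi D_0}{(1-d\xi)(z-z_1)},$$
because the product of this matrix with $I-\xi D/(z-z_1)$ is holomorphic at $z_1$.

**Poles.** Fix a small closed disc $\Delta$ about $1/d$. For large integers $l$, the equation
$$\rho w_1-\tfrac12\log\rho=\log\xi+2\pi il$$
has a solution $\rho_l(\xi)\sim2\pi il/w_1$, holomorphic in $\xi\in\Delta$. Its argument tends to $-\varphi_*$.

Solutions of Riemann–Hilbert problems are stable under small perturbations of the jumps. Hence, for $\rho=\rho_l(\xi)$,
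$$(T_1)_{12}\longrightarrow\frac{\xi(D_0)_{12}}{1-d\xi}\qquad\text{uniformly on }\partial\Delta .$$
The limit has a nonzero integral around $\partial\Delta$. So for every large $l$, the meromorphic function $(T_1)_{12}$ has a pole in $\Delta$. By (18), $V_n=\partial_x(R_1)_{12}$ has a pole at the corresponding point $x_l$.

These poles tend to infinity, and $\arg x_l\to-n\varphi_*/N=-A_n$. Their conjugates are also poles. This completes the proof of Theorem 1. ∎
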